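# Hodge theory on singular Kähler–Einstein spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish $L^2$ Hodge theory for the incomplete Kähler–Einstein metrics on compact Kähler spaces with klt singularities. The minimal and maximal extensions of the de Rham differential agree, and the harmonic forms compute intersection cohomology and decompose into types. On polarised varieties the Hodge Laplacian has discrete spectrum. No asymptotic model of the metric is needed: the Hodge theorem holds for every Kähler current with bounded potential that is smooth off an analytic set. The main tool is an estimate which also applies to compact Kähler manifolds: in every degree, the reciprocals of the positive eigenvalues are Lipschitz functions of the Kähler potential in the supremum norm, with a constant depending only on the dimension.

## 1 Introduction

Consider a compact Kähler space $X$ with klt singularities, whose canonical class is ample or numerically trivial. Eyssidieux, Guedj and Zeriahi [EGZ09] constructed Kähler–Einstein metrics on the regular part of such spaces. These metrics have bounded potentials, but they are incomplete, and their behaviour near the singularities is in general unknown. Does the Hodge theorem hold for them, and which cohomology do their harmonic forms compute?

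The work of Cheeger [Che80] on cones suggests intersection cohomology, and Cheeger, Goresky and MacPherson [CGM82] conjectured this answer for the Fubini–Study metric. For isolated singularities their conjecture was proved by Ohsawa [Ohs91]. In that case Pardon and Stern [PS01] obtained the Hodge decomposition, and Grieser and Lesch [GL02] proved the $L^2$ Stokes theorem and discreteness of the spectrum away from the middle degrees. Specially constructed complete metrics were treated by Saper [Sap92] and by Shentu and Zhao [SZ21]. All these results use an explicit form of the metric. For Kähler–Einstein metrics such a form is available only in special cases, such as orbifold points or the conical points of [HS17].

A different approach is due to Guo, Phong, Song and Sturm [GPSS23], who obtained Sobolev inequalities and eigenvalue bounds on singular Kähler spaces without any local model. Their results concern functions and rest on the maximum principle. On forms this principle is unavailable, and the Bochner formula involves the full curvature tensor. To our knowledge, even the finite dimensionality of the $L^2$-cohomology of a general singular Kähler–Einstein metric has remained open.

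In this article we answer the above question for all klt singularities (Theorem 5.1 and Corollary 5.2). We replace asymptotic models by the estimate
$$
\left|\frac1{\lambda^k_j(\omega+dd^c\tau)}-\frac1{\lambda^k_j(\omega)}\right|\le 16\,n\,\operatorname{osc}\tau , \tag{1.1}
$$
where $n=\dim X$ and $\lambda_j^k$ is the $j$-th positive eigenvalue on $k$-forms. For functions on a compact manifold, the underlying variational formula was computed by Apostolov, Jakobson and Kokarev [AJK15].

Our method loosely resembles an idea of van den Dungen [Dun18]. Following Higson (see [HR00, §10.8]), he replaces a symmetric operator by self-adjoint models which agree with it on compact sets. He observes that each model may be *rescaled independently* without changing the class it represents, and uses this freedom to make local estimates uniform. Rescaling appears twice in our argument. First we rescale one summand of the operator on a complete local model, which leaves the associated complex unchanged up to isomorphism. Later we localise the metric itself, rescaling each localisation so that the constant in (1.1) remains uniform.

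The article is arranged as follows. In Section 2 we prove the Stokes theorem and the Kähler identities for Kähler currents. Section 3 contains the proof of (1.1) and shows that Hodge theory does not depend on the bounded potential. It then suffices to understand one reference metric, for which we take the ambient metric. This is the setting of [CGM82]. Since we need it for arbitrary singularities, we include a full proof in Section 4. In Section 5 we deduce the results on Kähler–Einstein metrics.

### 1.1 Notation

Let $X$ be a compact reduced complex space of pure dimension $n\ge1$. We fix a Kähler form $\omega_X$, given in local embeddings by smooth strictly plurisubharmonic potentials. Let $Z\supset X_{\rm sing}$ be a nowhere dense analytic subset, and put $M:=X\setminus Z$.

We write $d^c=i(\bar\partial-\partial)$. A *test form* is a smooth form with compact support in the manifold under consideration. The operator $d_{\min}$ is the $L^2$-closure of $d$ on test forms, $d_{\max}$ is the distributional extension, and $H_{(2)}^\bullet$ is the cohomology of $d_{\max}$. On a Kähler manifold we put $L=\omega\wedge$ and $\Lambda=L^*$, so that $\|L\|\le n$. The operator $P$ multiplies $(p,q)$-forms by $p$.

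A *differential* is a closed densely defined operator $T$ with $\operatorname{Ran}T\subset\operatorname{Ker}T$. Then $T+T^*$ is self-adjoint (see [BL92]), and we set
$$
\Delta_T:=(T+T^*)^2,\qquad R_T:=(1+\Delta_T)^{-1},\qquad F_T:=TR_T^{1/2}.
$$

When Hermitian metrics converge in $C^\infty_{\rm loc}$, we identify their $L^2$-spaces with that of the limit, using the unique pointwise positive bundle maps which are $L^2$-unitary. These maps commute with $P$ and with functions, and converge to the identity in $C^\infty_{\rm loc}$.

## 2 The de Rham operator of a Kähler current

In this section we show that a Kähler metric on $M$ which dominates a multiple of $\omega_X$ requires no boundary conditions.

### 2.1 Convergence of differentials

The orthogonal projection onto the graph of a differential $T$ is
$$
\Gamma_T=\begin{pmatrix}1-T^*TR_T&T^*R_T\\ TR_T&TT^*R_T\end{pmatrix}
=\begin{pmatrix}1-F_T^*F_T&F_T^*R_T^{1/2}\\ F_TR_T^{1/2}&F_TF_T^*\end{pmatrix}. \tag{2.1}
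$$
In particular, $R_T$ is the difference of the diagonal entries. We write $T_j\to T$ if $\Gamma_{T_j}\to\Gamma_T$ strongly.

**Lemma 2.1.**

1. *Suppose that each element of a dense subspace of the graph of $T$ is a limit of elements of the graphs of $T_j$, and likewise for the adjoints. Then $T_j\to T$.*
2. *If $T_j\to T$, then $T_j^*\to T^*$, and $R_{T_j},F_{T_j},F_{T_j}^*$ converge strongly to $R_T,F_T,F_T^*$.*

*Proof.* The orthogonal complement of the graph of $T$ consists of the pairs $(-T^*v,v)$. This gives (1) and the convergence of the adjoints. By (2.1), $R_{T_j}$ converges strongly, and hence so does its square root. Also $F_{T_j}R_{T_j}^{1/2}\to F_TR_T^{1/2}$ strongly. Since $\|F_{T_j}\|\le1$ and $R_T^{1/2}$ has dense range, $F_{T_j}\to F_T$ strongly. The same argument applies to $F_{T_j}^*$. ∎

### 2.2 Rescaled local models

**Assumption 2.2.** Let $Y\ni0$ be an analytic subset of pure dimension $n\ge1$ in a neighbourhood of the closed ball $\bar B_r\subset\mathbb C^N$. Let $g$ be holomorphic on this neighbourhood, with $|g|<\frac12$. We assume that $g$ vanishes at $0$ and on $Y_{\rm sing}$, and that its zero set is nowhere dense in $Y$. Let $\omega$ be a Kähler metric on $Y\setminus g^{-1}(0)$ with $\omega\ge c\,dd^c|z|^2$ for some $c>0$.

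Put $W:=Y\cap B_r$ and $W^\circ:=W\setminus g^{-1}(0)$. Fix a smooth convex function $\kappa$ on $[0,1)$ which vanishes on $[0,\frac14]$ and equals $-\log(1-t)+\text{const}$ near $1$. With $\rho:=\kappa(|z|^2/r^2)$ and $\ell:=\log|g|$, we define on $W^\circ$
$$
\hat\omega:=\omega+r^2dd^c\rho,\qquad
\hat\omega_\epsilon:=\hat\omega-\epsilon\,dd^c\log(-\ell)=\hat\omega+\epsilon\,\ell^{-2}\,d\ell\wedge d^c\ell .
$$
We have $\hat\omega=\omega$ on $B_{r/2}$, and $d\rho$ and $dg$ are $\hat\omega$-bounded. For $\epsilon>0$, the proper function $\rho+\log(-\ell)$ has $\hat\omega_\epsilon$-bounded differential, so $\hat\omega_\epsilon$ is complete.

For $a\in\mathbb R$ consider
$$
d_a:=e^{a\ell}de^{-a\ell}=d-a\,d\ell\wedge,\qquad T_a:=\sqrt2\,(\bar\partial-a\,\partial\ell\wedge).
$$
Both square to zero, the latter because $\ell$ is pluriharmonic. We write $d_{a,\epsilon}$ and $T_{a,\epsilon}$ for their closures with respect to $\hat\omega_\epsilon$. The extensions $d_{a,\min}$ and $d_{a,\max}$ refer to $\hat\omega$. With $U:=(-1)^P$ and real $t\ne0$, we have
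$$
t^PT_a\,t^{-P}=T_{ta},\qquad \sqrt2\,T_a=d_a+Ud_{-a}U. \tag{2.2}
$$
Thus the second summand of $T_a$ can be rescaled by a bounded similarity, although it is an unbounded operator. This rescaling and the next lemma are rank one cases of Simpson's $\mathbb C^*$-action and Kähler identities [Sim92].

**Lemma 2.3.** *The differentials $d_{a,\epsilon}$ and $T_{a,\epsilon}$ have the same Laplacian $\Delta_{a,\epsilon}$. It commutes with $L$, and*
$$
U\Delta_{-a,\epsilon}U=\Delta_{a,\epsilon},\qquad \sqrt2\,F_{T_{a,\epsilon}}=F_{d_{a,\epsilon}}+UF_{d_{-a,\epsilon}}U .
$$

*Proof.* Write $d_a=D'+D''$ with $D'=\partial-a\,\bar\partial\ell\wedge$ and $D''=\bar\partial-a\,\partial\ell\wedge$. These operators anticommute and square to zero. The Kähler identities, together with their commutators with $\ell$, give $[\Lambda,D'']=-iD'^*$ and $[\Lambda,D']=iD''^*$. As in the untwisted case, it follows that the two Laplacians agree and commute with $L$ on test forms. By completeness, test forms are a core for them [Cher73]. The displayed identities now follow from (2.2). ∎

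**Lemma 2.4.** *For $\mu,\epsilon>0$, the function $a\mapsto\mu(\mu+\Delta_{a,\epsilon})^{-1}$ on $(0,\infty)$ extends holomorphically to $\Sigma:=\{|\arg a|<\pi/6n\}$, with norm at most $4$.*

*Proof.* Let $\iota$ be the inclusion of the graph $V$ of $\mu^{-1/2}T_{1,\epsilon}$. By (2.2), the graph of $\mu^{-1/2}T_{a,\epsilon}$ is $a^PV$, and the projection onto it is
$$
\Pi(a)=a^P\iota\,(\iota^*a^{2P}\iota)^{-1}\iota^*a^P .
$$
For $a\in\Sigma$ we have $\operatorname{Re}\langle v|a^{2P}v\rangle\ge\frac12\|a^Pv\|^2$, so this formula is holomorphic on $\Sigma$. Write $\Pi(a)x=a^Pv$ with $v\in V$. Then
$$
\tfrac12\|a^Pv\|^2\le|\langle v|a^Px\rangle|\le\|a^Pv\|\,\|x\|,
$$
so $\|\Pi(a)\|\le2$. Now take the difference of the diagonal entries. ∎

**Lemma 2.5.** *Let $b>0$. As $\epsilon\to0$ we have $d_{b,\epsilon}\to d_{b,\max}$ and $d_{-b,\epsilon}\to d_{-b,\min}$. As $b\to0$ we have $d_{b,\max}\to d_{\max}$ and $d_{-b,\min}\to d_{\min}$.*

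*Proof.* Let $\Gamma_{a,\epsilon}$ be the graph projection of $d_{a,\epsilon}$. Approximation by test forms shows that $\Gamma_{a,\epsilon}x\to0$ if $x$ is orthogonal to the graph of $d_{a,\max}$, and that $\Gamma_{a,\epsilon}x\to x$ if $x$ lies in the graph of $d_{a,\min}$.

Let $x$ lie in the graph of $d_{b,\max}$, and put $x_a:=e^{(a-b)\ell}x$. This is bounded and holomorphic for $\operatorname{Re}a>b$, and lies in the graph of $d_{a,\max}$ for real $a\ge b$. For $a\ge b+1$ it even lies in the graph of $d_{a,\min}$. Indeed, if $\chi\in C_c^\infty(\mathbb R)$ equals $1$ near $0$, then the compactly supported functions $\chi_j:=\chi(\rho/j)\chi(\ell/j)$ satisfy $|g|\,|d\chi_j|\le C/j$.

Fix a pair $\xi$ of test forms. In $\langle\xi|\Gamma_{a,\epsilon}y\rangle$ we can move the differential operators of (2.1), which are polynomial in $a$, onto $\xi$. By Lemma 2.4, this function of $a$ extends holomorphically to $\Sigma$. It is bounded by $C\|y\|$ on compact subsets, uniformly for $\epsilon\le1$. Hence the functions
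$$
k_\epsilon(a):=\langle\xi|(\Gamma_{a,\epsilon}-1)x_a\rangle
$$
form a normal family on $\Sigma\cap\{\operatorname{Re}a>b\}$. They tend to zero on $[b+1,\infty)$, and so by Vitali's theorem on $(b,\infty)$. For $a$ slightly larger than $b$, the Cauchy estimates give
$$
|k_\epsilon(a)-k_\epsilon(b)|\le\|\xi\|\,\|x_a-x\|+C|a-b|
$$
uniformly in $\epsilon$. Therefore $k_\epsilon(b)\to0$. So $\Gamma_{b,\epsilon}x\to x$ weakly, and hence in norm, since the $\Gamma_{b,\epsilon}$ are projections. This proves $d_{b,\epsilon}\to d_{b,\max}$.

If $x$ lies in the graph of $d_{\max}$, then $e^{b\ell}x$ lies in the graph of $d_{b,\max}$ and tends to $x$ as $b\to0$. Test forms are a core for $d_{\max}^*$, so Lemma 2.1 gives $d_{b,\max}\to d_{\max}$. The statements for $-b$ follow by taking adjoints, because the formal adjoint of $d_{-b}$ is $-{*}d_b{*}$. ∎

### 2.3 The Stokes theorem

**Proposition 2.6.** *On $(W^\circ,\hat\omega)$ we have $d_{\min}=d_{\max}$, and the Laplacian commutes with $P$ and $L$.*

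*Proof.* We take strong limits, first as $\epsilon\to0$ and then as $a\to0^+$. By Lemmas 2.1 and 2.5, the operators $(1+\Delta_{\pm a,\epsilon})^{-1}$ converge to $R_+:=R_{d_{\max}}$ and $R_-:=R_{d_{\min}}$ respectively. By Lemma 2.3, $R_+$ commutes with $L$, and $R_-=UR_+U$.

The same lemmas show that $F_{T_{a,\epsilon}}$ and its adjoint converge. By (2.1), $\Gamma_{T_{a,\epsilon}}$ then converges to a projection $\Pi$, and $R_+$ is the difference of the diagonal entries of $\Pi$. From (2.2) we have
$$
(1-\Gamma_{T_{2a,\epsilon}})\,2^P\,\Gamma_{T_{a,\epsilon}}=0,
$$
and in the limit $(1-\Pi)2^P\Pi=0$. As $2^P$ is self-adjoint, $\Pi$ commutes with $P$. Hence so does $R_+$, and $R_-=UR_+U=R_+$. The common range of these resolvents is a core for both $d_{\min}$ and $d_{\max}$. ∎

**Theorem 2.7.** *Let $\omega$ be a Kähler metric on $M$ with $\omega\ge c\,\omega_X$ for some $c>0$. Then $d_{\min}=d_{\max}=:d$. Writing $D:=d+d^*$, the Laplacian $\Delta:=D^2$ commutes with $P$, $L$ and $\Lambda$.*

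*Proof.* Assumption 2.2 can be arranged around each point of $X$, with $g$ vanishing on $Z$. Choose finitely many smooth real functions $\chi_j$ on $X$, supported in the corresponding balls $B_{r/2}$, with $\sum\chi_j^2=1$. Their differentials are $\omega$-bounded.

For forms compactly supported in $B_{r/2}$, Proposition 2.6 and multiplication by a cut-off give
$$
\operatorname{Dom}d^{M}_{\max}\subset\operatorname{Dom}d^{W^\circ}_{\max}=\operatorname{Dom}d^{W^\circ}_{\min}\subset\operatorname{Dom}d^{M}_{\min}.
$$
This proves $d_{\min}=d_{\max}$. It also shows that the global and local operators $D$ coincide on such forms. For $u\in\operatorname{Dom}D$ we have
$$
\|Du\|^2=\sum_j\|D\chi_ju\|^2-\sum_j\big\||d\chi_j|\,u\big\|^2 .
$$
By Proposition 2.6, the pointwise unitaries $e^{itP}$ and $e^{it(L+\Lambda)}$ preserve the local domains and each term on the right. Hence they commute with $\Delta$. Since $\Delta$ preserves degrees, it commutes with $L$ and $\Lambda$ separately. ∎

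## 3 Dependence on the potential

This section contains the central estimate. We prove it first for compactly supported changes of the metric, and then remove this restriction by localisation.

**Definition 3.1.** A Kähler metric $\omega$ on $M$ is *admissible* if $\omega=\omega_X+dd^c\phi$ for a bounded $\phi\in C^\infty(M,\mathbb R)$, and $\omega\ge c\,\omega_X$ for some $c>0$. We call $\omega$ *Fredholm* if $0$ is not in the essential spectrum of $\Delta$.

The Fredholm property is equivalent to $\dim H^\bullet_{(2)}<\infty$, so it depends only on the quasi-isometry class [BL92]. We write $\mathcal H(\omega):=\operatorname{Ker}\Delta$. With $\Delta^k$ denoting the Laplacian on $k$-forms, we put
$$
\lambda_j^k(\omega):=\sup\{\lambda\ge0:\operatorname{rank}1_{(0,\lambda)}(\Delta^k)<j\}.
$$
If the spectrum is discrete, this is the $j$-th positive eigenvalue.

### 3.1 Compactly supported variations

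**Assumption 3.2.** Let $\omega_s=\omega+s\,dd^c\tau$, $0\le s\le1$, be admissible and Fredholm, where $\tau\in C^\infty(M,\mathbb R)$ is constant outside a compact subset of $M$.

The inner products $\langle\cdot|\cdot\rangle_s$ are equivalent and depend smoothly on $s$. Their derivative is
$$
\tfrac{d}{ds}\langle v|u\rangle_s=\langle v|Au\rangle_s,\qquad A:=[\Lambda,\,dd^c\tau\wedge].
$$
To see this, diagonalise $dd^c\tau$ with eigenvalues $\gamma_i$ in an $\omega_s$-unitary coframe. On $e_I\wedge\bar e_J$, both sides are given by the factor $\sum_i\gamma_i-\sum_{I}\gamma_i-\sum_{J}\gamma_i$.

The next lemma controls $A$ without derivatives of $\tau$. All norms and operators refer to $\omega_s$.

**Lemma 3.3.** *For $u,v\in\operatorname{Dom}\Delta$ we have*
$$
|\langle v|Au\rangle|\le2n\Big(\|\tau u\|\,\|\Delta v\|+\|\tau\|_\infty\big(2\|Du\|\,\|Dv\|+\|\Delta u\|\,\|v\|\big)\Big).
$$
*In particular, $|\langle u|Au\rangle|\le8n\|\tau\|_\infty\|u\|\,\|\Delta u\|$.*

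*Proof.* We have $d^c=J^{-1}dJ$, where $J=i^{p-q}$ on $(p,q)$-forms. By Theorem 2.7, $J$ commutes with $\Delta$. Hence each of $d,d^c,d^*,d^{c*}$ commutes with $\Delta$ and is dominated by $|D|$. A product of two of them is therefore dominated by $\Delta$.

The operator $dd^c\tau\wedge$ is the anticommutator of $d$ and $[d^c,\tau]$. This gives
$$
\langle v|dd^c\tau\wedge u\rangle=\langle d^{c*}d^*v|\tau u\rangle-\langle d^*v|\tau d^cu\rangle+\langle d^{c*}v|\tau du\rangle-\langle v|\tau d^cdu\rangle .
$$
For compactly supported $\tau$ the integration by parts is justified by interior regularity, and for constant $\tau$ both sides vanish. We apply this identity to the pairs $(u,Lv)$ and $(\Lambda u,v)$, and use that $L$ and $\Lambda$ commute with $\Delta$ and $\tau$. The last statement follows from $\|Du\|^2\le\|u\|\,\|\Delta u\|$. ∎

**Proposition 3.4.** *The function $s\mapsto\lambda_j^k(\omega_s)^{-1}$ is Lipschitz with constant $16n\operatorname{osc}\tau$.*

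*Proof.* After adding a constant to $\tau$, we may assume $2\|\tau\|_\infty=\operatorname{osc}\tau$. Let $\mathcal B$ be the closed subspace of exact forms of degrees $k$ and $k+1$, which is independent of $s$. By the polar decomposition of $d$, the operator $\Delta|_{\mathcal B}$ is unitarily equivalent to the restriction of $\Delta^k$ to $(\operatorname{Ker}\Delta^k)^\perp$. On $\mathcal B$ consider the quadratic forms
$$
p_s(f):=\|f\|_s^2,\qquad q_s(f):=\min\{\|u\|_s^2:du=f\}=\langle f|\Delta^{-1}f\rangle_s .
$$
The min-max principle gives
$$
\lambda_j^k(\omega_s)^{-1}=\inf_{\operatorname{codim}V<j}\ \sup_{0\ne f\in V}\frac{q_s(f)}{p_s(f)}, \tag{3.1}
$$
which is continuous in $s$.

The orthogonal projection onto $\operatorname{Ker}d$ depends smoothly on $s$ in norm, and hence so do $p_s$ and $q_s$. The minimiser $u=d^*\Delta^{-1}f$ is orthogonal to $\operatorname{Ker}d$, while its $s$-derivative lies in $\operatorname{Ker}d$. Therefore $\dot p_s(f)=\langle f|Af\rangle$ and $\dot q_s(f)=\langle u|Au\rangle$.

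Fix $s$, and put $\lambda:=\lambda_j^k(\omega_s)$ and $Q_t:=q_{s+t}-\lambda^{-1}p_{s+t}$. The spectral subspace $V\subset\mathcal B$ for $[\lambda,\infty)$ has codimension less than $j$. Split $f\in V$ as $f_1+f_2$ according to the intervals $[\lambda,2\lambda]$ and $(2\lambda,\infty)$. Then $Q_0(f)\le-\|f_2\|^2/2\lambda$.

The minimiser $u_1$ for $f_1$ also has spectral support in $[\lambda,2\lambda]$, and $\|u_1\|^2\le\lambda^{-1}\|f_1\|^2$. So Lemma 3.3 yields
$$
|\dot Q_0(f_1)|\le32n\|\tau\|_\infty\|f_1\|^2 .
$$
Since $\dot Q_0$ is a bounded form, there are constants $C,C'$, independent of $t$ and $f$, such that
$$
\begin{aligned}
Q_t(f)&\le-\frac{\|f_2\|^2}{2\lambda}+|t|\big(32n\|\tau\|_\infty\|f\|^2+C\|f\|\,\|f_2\|\big)+Ct^2\|f\|^2\\
&\le\big(16n\operatorname{osc}\tau\,|t|+C't^2\big)\|f\|^2 .
\end{aligned}
$$
Using $V$ in (3.1), we obtain
$$
\lambda_j^k(\omega_{s+t})^{-1}\le\lambda_j^k(\omega_s)^{-1}+16n\operatorname{osc}\tau\,|t|+O(t^2).
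$$
A continuous function with this property at every $s$ has the stated Lipschitz constant. ∎

**Lemma 3.5.** *For $h\in\mathcal H(\omega)$, let $h_s$ be the $\omega_s$-harmonic representative of its class in $H^\bullet_{(2)}$. The map $h\mapsto h_s$ is unitary and intertwines $P$ and $L$. For every test form $\gamma$ we have*
$$
|\langle\gamma|\dot h_s\rangle_s|\le2n\|\tau h_s\|\,\|\Delta\gamma\| .
$$

*Proof.* Let $E$ be the projection onto exact forms. The form $\dot h_s$ is exact, and differentiating $\langle du|h_s\rangle_s=0$ gives $\dot h_s=-EAh_s$. Lemma 3.3 with $v=E\gamma$ gives the estimate.

The same lemma shows that $\langle v|Au\rangle=0$ for harmonic $u,v$. Since $P$ preserves harmonic forms, both $\langle h_s'|h_s\rangle_s$ and $\langle h_s'|Ph_s\rangle_s$ have zero derivative for all $h,h'\in\mathcal H(\omega)$. Finally, $\omega_s\wedge h_s$ is harmonic and represents the class of $\omega\wedge h$. ∎

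### 3.2 Localised metrics

Now let $\omega$ and $\omega'$ be arbitrary admissible metrics, with potentials $\phi$ and $\phi'$. They need not be quasi-isometric. We normalise so that $0\le\phi'-\phi\le B:=\operatorname{osc}(\phi'-\phi)$.

By [Dem90, Lemma 5], there is a smooth function $\psi\le0$ on $M$ which tends to $-\infty$ along $Z$ and satisfies $\omega_X+dd^c\psi>0$. Let $\max_\alpha$ be a regularised maximum. Thus $\max_\alpha$ is smooth, convex and non-decreasing, and commutes with adding the same constant to both arguments. It lies within $\alpha$ of the maximum, and equals it when the arguments differ by at least $\alpha$.

**Definition 3.6.** For $0<\alpha<1$, the *localisation* of $\omega'$ relative to $\omega$ is $\omega_\alpha:=\omega_X+dd^c\phi_\alpha$, where
$$
\phi_\alpha:={\max}_\alpha\big((1-\alpha)\phi'+\alpha\psi,\ \phi-\sqrt\alpha\big).
$$

Each $\omega_\alpha$ is a Kähler metric. The second argument dominates near $Z$, while on any compact subset of $M$ the first dominates for small $\alpha$. Hence:

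- (a) $\phi_\alpha-\phi$ is constant outside a compact subset of $M$;
- (b) $-o(1)\le\phi_\alpha-\phi\le B+o(1)$ as $\alpha\to0$;
- (c) $\phi_\alpha\to\phi'$ in $C^\infty_{\rm loc}(M)$.

**Theorem 3.7.** *If $\omega$ is Fredholm, then so is $\omega'$, and for all $j,k$,*
$$
\big|\lambda_j^k(\omega')^{-1}-\lambda_j^k(\omega)^{-1}\big|\le16n\operatorname{osc}(\phi'-\phi).
$$
*Moreover, there is a canonical unitary $\mathcal H(\omega)\to\mathcal H(\omega')$. It preserves bidegrees and de Rham classes on $M$, and commutes with $L$ and with complex conjugation.*

*Proof.* By (a), $\omega_\alpha$ is admissible and Fredholm, with $\dim\mathcal H(\omega_\alpha)=\dim\mathcal H(\omega)$. By (b) and Proposition 3.4,
$$
\lambda_j^k(\omega_\alpha)^{-1}\le\lambda_j^k(\omega)^{-1}+16nB+o(1). \tag{3.2}
$$
Let $\Delta_\alpha$ and $\Delta'$ be the Laplacians of $\omega_\alpha$ and $\omega'$. By Theorem 2.7, test forms are a core for both $d$ and $d^*$ with respect to $\omega'$. So (c) and Lemma 2.1 show that $\Delta_\alpha\to\Delta'$ in the strong resolvent sense. Thus $\eta(\Delta_\alpha)\to\eta(\Delta')$ strongly for every bounded continuous function $\eta$.

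Rank cannot increase under strong limits. Taking $\eta$ to be non-zero precisely on $(0,\lambda)$, we deduce from (3.2) that
$$
\lambda_j^k(\omega')^{-1}\le\lambda_j^k(\omega)^{-1}+16nB .
$$
In particular, all these Laplacians have a common spectral gap above zero. So the harmonic projections converge strongly, and $\dim\mathcal H(\omega')\le\dim\mathcal H(\omega)$. Hence $\omega'$ is Fredholm. Exchanging $\omega$ and $\omega'$ proves the estimate and the equality of the dimensions. The harmonic projections, having the same finite rank, therefore converge in norm.

For $h\in\mathcal H(\omega)$, let $h_\alpha$ be its $\omega_\alpha$-harmonic representative. We claim that $h_\alpha$ converges. As $\alpha,\beta\to0$, properties (a)–(c) also hold for convex combinations of $\phi_\alpha$ and $\phi_\beta$. So the harmonic projections converge in norm uniformly along the segments joining $\omega_\alpha$ to $\omega_\beta$.

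The functions $\tau=\phi_\beta-\phi_\alpha$ are uniformly bounded and tend to zero locally uniformly. As $\mathcal H(\omega')$ is finite-dimensional, it follows that $\sup_s\|\tau h_s\|\to0$ along these segments. Applying Lemma 3.5 to ${*}_s\bar\gamma$ and integrating in $s$, we find that $\int(h_\beta-h_\alpha)\wedge\gamma\to0$ for every test form $\gamma$.

Thus $h_\alpha$ converges as a current. By the norm convergence of the projections, it converges in $L^2$ to an element of $\mathcal H(\omega')$. The same argument shows that the limit is independent of the choices in Definition 3.6. The stated properties hold for $h\mapsto h_\alpha$ by Lemma 3.5, and they pass to the limit. ∎

## 4 The reference metric

To apply Theorem 3.7 we need one metric whose Hodge theory is known, and we now treat $\omega_X$.

For a reduced complex space $Y$ of pure dimension $n$, let $\mathcal L_Y^\bullet$ be the sheaf of forms $u$ on $Y_{\rm reg}$ such that $u$ and $du$ are square-integrable locally on $Y$. Here we use the Euclidean metric of any local embedding. This is a complex of fine sheaves. We normalise the intersection complex $IC_Y$ to equal $\mathbb C$ in degree $0$ on $Y_{\rm reg}$.

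Let $Y'\supset Y_{\rm sing}$ be a nowhere dense analytic set. Suppose that $u$ has compact support in $Y$, and that $u$ and $du$ are square-integrable on $Y\setminus Y'$. By Proposition 2.6 and a partition of unity, $u$ is a graph norm limit of test forms on $Y\setminus Y'$. Hence removing $Y'$ does not change $\mathcal L_Y$. Moreover, $\int d(u\wedge v)=0$ for sections $u,v$ of $\mathcal L_Y$ whenever one of them has compact support.

### 4.1 Local solvability

We work under Assumption 2.2, with $\omega=dd^c|z|^2$. The following estimate goes back to Donnelly and Fefferman [DF83], and we use Gromov's proof [Gro91].

**Lemma 4.1.** *There is a constant $C=C(n,\kappa)$ such that, for every $a\ge0$, the Laplacian of $d_{a,\max}$ is at least $(Cr)^{-2}$ in degrees less than $n$.*

*Proof.* We have $\hat\omega_\epsilon=d\theta$, where $\theta=d^c(|z|^2+r^2\rho-\epsilon\log(-\ell))$ has $\hat\omega_\epsilon$-norm at most $C(r+\sqrt\epsilon)$. For a test form $u$ of degree less than $n$, we have $Lu=d_a(\theta\wedge u)+\theta\wedge d_au$. Since $L$ commutes with $\Delta_{a,\epsilon}$,
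$$
\|u\|^2\le\|Lu\|^2=\langle d_a^*Lu|\theta\wedge u\rangle+\langle Lu|\theta\wedge d_au\rangle\le2n\|\theta\|_\infty\|u\|\,\|\Delta_{a,\epsilon}^{1/2}u\| .
$$
The resulting lower bound passes to the limits of Lemma 2.5. ∎

For $a=0$, the Hodge star gives the same bound in degrees greater than $n$. The non-zero spectrum in degree $n$ is contained in that of degrees $n\pm1$. So on $(W^\circ,\hat\omega)$ we have
$$
1=H+dS+Sd,\qquad S:=d^*\Delta^{-1}(1-H),\qquad\|S\|\le Cr, \tag{4.1}
$$
where the harmonic projection $H$ vanishes outside degree $n$.

The strategy of solving with compact supports, starting from an integral along a flow, and then dualising is borrowed from [SZ21].

**Lemma 4.2.** *Let $r$ be sufficiently small and $k\le n$. Every closed section $f$ of $\mathcal L_Y^k$ with compact support in $W$ equals $du$ for a section $u$ of $\mathcal L_Y^{k-1}$ supported in $\bar W$.*

*Proof.* *Step 1: a primitive of moderate growth.* Choose a resolution $\pi\colon\tilde Y\to Y$ near $0$ which is an isomorphism over $\{g\neq0\}$, and on which $g$ and the ideal $(z_1,\dots,z_N)$ are locally generated by monomials. In coordinates $w$ centred at a point of $\pi^{-1}(0)$, the functions $|z|$ and $|g|$ then equal $|w^\alpha|$ and $|w^\beta|$ up to smooth positive factors.

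Choose $i$ with $\alpha_i>0$, and let $\xi$ be the radial vector field in the variable $w_i$. Then $\xi\log|z|$ and $\xi\ell$ are smooth, and the former is positive near the centre. Patching and normalising, we obtain a smooth vector field $\xi$ near $\pi^{-1}(0)$ with $\xi|z|=|z|$ and $|\xi\ell|\le C$. Take $r$ so small that $\xi$ is defined on $\{|z|\le2r\}$.

Let $\Phi_t$ be the flow of $\xi$. On $W^\circ$ put
$$
v:=-\int_0^\infty\Phi_t^*(\iota_\xi f)\,dt,
$$
where the integrand is zero for $e^t|z|\ge r$. By Cartan's formula $dv=f$, and $v$ has compact support in $W$.

By the Nullstellensatz, $\pi^*\omega$ is comparable to a smooth metric on $\tilde Y$ up to powers of $|g|$. For the smooth metric, $\Phi_t^*$ has $L^2$-norm at most $Ce^{Ct}$. Moreover $|g|\le e^{Ct}\Phi_t^*|g|$, and $|g|\le C|z|\le Ce^{-t}$ on the support of the integrand. It follows that $e^{a\ell}v\in L^2$ for all large $a$.

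*Step 2: a square-integrable primitive.* We claim that $f=du$ with $u\in L^2(\hat\omega)$. For $k<n$ this follows from (4.1). For $k=n$, let $H_a$ be the harmonic projection of $d_{a,\max}$. It is the strong limit of $\mu(\mu+\Delta_{a,\epsilon})^{-1}$ as $\epsilon\to0$ and then $\mu\to0$. By Lemma 2.4 and Vitali's theorem, $a\mapsto H_ae^{a\ell}f$ is weakly real-analytic on $(0,\infty)$.

By Step 1 this function vanishes for large $a$, and hence for all $a>0$. So the $d_a$-closed form $e^{a\ell}f$ lies in the closure of the range of $d_{a,\max}$. Lemma 4.1 gives $e^{a\ell}f=d_au_a$ with $\|u_a\|\le Cr\|f\|$. A weak limit $u$ as $a\to0$ satisfies $du=f$.

*Step 3: extension by zero.* Put $\nu:=1+\kappa'(|z|^2/r^2)$. Relative to $\omega$, the metric $\hat\omega$ has $n-1$ eigenvalues equal to $\nu$, and one in $[\nu,C\nu^2]$. The ratio of the two $L^2$-densities of an $m$-form therefore lies between $C^{-1}\nu^{n-m-1}$ and $C\nu^{n-m+1}$. Since $\deg u<n$, we get $u\in L^2(\omega)$.

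Let $\gamma$ be a test form on $Y\setminus g^{-1}(0)$ of degree $2n-k\ge n$. On the shell $\{j\le\rho\le j+1\}$ we have $\nu=O(e^j)$. The shell meets $\operatorname{supp}\gamma$ in a set of $\omega$-volume $O(e^{-j})$, because $|z|$ has no critical points there. So the $L^2(\hat\omega)$-norms of $\gamma$ on these shells are bounded, while those of $u$ tend to zero.

Let $\chi_j=\chi(\rho-j)$ be cut-offs falling from $1$ to $0$ across the shells. Their differentials are uniformly $\hat\omega$-bounded, so $\int d\chi_j\wedge u\wedge\gamma\to0$. Hence the extension of $u$ by zero still satisfies $du=f$. ∎

### 4.2 Cohomology and compactness

We express compactness in a form which is invariant under bi-Lipschitz maps, as in the div-curl lemma. Consider sequences $u_i,v_i$ of sections of $\mathcal L_Y$ of complementary degrees, supported in a fixed compact set and bounded in the graph norm. We say that $Y$ has *property (C)* if $\int u_i\wedge v_i\to0$ whenever one of the sequences tends weakly to zero. This property is local, by a partition of unity. By subtracting a weak limit, it suffices to check it when both sequences tend weakly to zero.

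We use Mostowski's theorem [Mos85]. Locally, $Y$ has a complex analytic stratification such that, at each point $y$ of a stratum of dimension $j$, there is a stratum-preserving bi-Lipschitz homeomorphism $(Y,y)\cong(N,y)\times(\mathbb C^j,0)$. Here $N$ is a complex analytic normal slice.

**Proposition 4.3.** *Every reduced complex space $Y$ of pure dimension has property (C), and $\mathcal L_Y\simeq IC_Y$.*

*Proof.* Both statements are local, the second by the axiomatic characterisation of $IC_Y$ [GM83]. We use induction on $n$, the case $n=0$ being trivial. Fix a point $0\in Y$, and shrink $Y$ so that all other points lie on strata of positive dimension.

*Step 1: away from $0$.* Bi-Lipschitz maps of the open strata preserve $\mathcal L$ and property (C), and $IC$ is a topological invariant. So we may consider $N\times\mathbb C^j$ with $j\ge1$. The $L^2$ Poincaré lemma in the second factor [Che80] and the induction hypothesis give
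$$
\mathcal L_{N\times\mathbb C^j}\simeq\mathrm{pr}^{-1}\mathcal L_N\simeq IC_{N\times\mathbb C^j}.
$$

For (C), let $u^\delta$ be the mollification of $u$ at scale $\delta$ in the second factor. Cartan's formula gives $u-u^\delta=dK_\delta u+K_\delta du$ with $\|K_\delta\|\le C\delta$. By the Stokes theorem, mollifying $u_i$ and $v_i$ therefore changes $\int u_i\wedge v_i$ by $O(\delta)$, uniformly in $i$. On each slice $N\times\{t\}$, the components of $u_i^\delta$ and $v_i^\delta$ are weakly null and bounded in the graph norm, with a bound independent of $t$. Property (C) for $N$ and dominated convergence give $\int u_i^\delta\wedge v_i^\delta\to0$. Thus both statements hold on $Y\setminus\{0\}$.

*Step 2: the costalk at $0$.* Let $e$ be the inclusion of $Y\setminus\{0\}$. By Step 1, $Re_*e^*\mathcal L$ is constructible. Its costalk at $0$ is zero, so its compactly supported cohomology vanishes on small balls. Hence $H^k_{\{0\}}(\mathcal L)\to H^k_c(W,\mathcal L)$ is an isomorphism for all small $r$. By Lemma 4.2, extension from $W$ to a slightly larger ball induces the zero map on $H_c^k$ for $k\le n$. Therefore
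$$
H^k_{\{0\}}(\mathcal L)=H^k_c(W,\mathcal L)=0\qquad(k\le n). \tag{4.2}
$$

*Step 3: the stalk at $0$.* Let $k\ge n$, and suppose that $H_c^{2n-k+1}(W,\mathcal L)$ is finite-dimensional. Put $W':=Y\cap B_{r/2}$. We claim that there are a compact set $K\subset W$ and a constant $C$ such that every closed $f\in\mathcal L^k(W)$ satisfies
$$
f=dw\ \text{ on }W',\qquad\|w\|_{W'}\le C\|f\|_K . \tag{4.3}
$$

Let $E$ be the Hilbert space of closed $(2n-k+1)$-forms supported in $\bar W'$. Exhaust $W$ by compact sets $K_m$, and let $E_m\subset E$ consist of the forms with a primitive supported in $K_m$. Each $E_m$ is a bounded image of a Hilbert space, and $\bigcup_mE_m$ has a finite-dimensional complement $E'$. By the Baire and open mapping theorems, $E=E_m\oplus E'$ for some $m$, and primitives can be chosen with a bound. Put $K:=K_m$.

Thus for each test form $\gamma$ of degree $2n-k$ on $W'_{\rm reg}$, there is $\gamma'$ supported in $K$ with $d\gamma'=d\gamma$ and $\|\gamma'\|\le C\|d\gamma\|$. By (4.2), $\gamma-\gamma'$ is exact with compact support. So
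$$
\Big|\int f\wedge\gamma\Big|=\Big|\int f\wedge\gamma'\Big|\le C\|f\|_K\|d\gamma\|,
$$
and the Riesz representation theorem gives (4.3).

For $k>n$ the finiteness hypothesis holds by (4.2), so $H^k(\mathcal L_0)=0$. The exact sequence
$$
H^n\big((Re_*e^*\mathcal L)_0\big)\to H^{n+1}_{\{0\}}(\mathcal L)\to H^{n+1}(\mathcal L_0)=0
$$
then shows that the hypothesis also holds for $k=n$. So $H^n(\mathcal L_0)=0$. Together with (4.2), this gives $\mathcal L\simeq\tau_{\le n-1}Re_*e^*\mathcal L\simeq IC_Y$.

*Step 4: property (C) at $0$.* Let $u_i,v_i$ be weakly null, and let $\chi$ be a cut-off supported in $B_{r/2}$ and equal to $1$ near $0$. By Step 1, $\int(1-\chi^2)u_i\wedge v_i\to0$. The operator $S$ equals its transpose for the wedge pairing up to sign. So (4.1) gives
$$
\int\chi u_i\wedge\chi v_i=\int H\chi u_i\wedge\chi v_i\ \pm\int S\chi u_i\wedge d(\chi v_i)\ \pm\int d(\chi u_i)\wedge S\chi v_i .
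$$
In the last two integrals, the terms containing $d\chi$ are supported away from $0$. They tend to zero by Step 1, since $S$ and $dS$ are bounded. The terms containing $\chi\,dv_i$ or $\chi\,du_i$ are $O(r)$, uniformly in $i$. As $r$ is arbitrarily small, this proves (C) for $\deg u_i\ne n$.

In degree $n$, (4.3) gives $H\chi u_i=dw_i$ on $W'$ with $w_i$ bounded. The first integral is then $\pm\int w_i\wedge d(\chi v_i)$, which tends to zero by the case just proved. ∎

**Corollary 4.4.** *For every Kähler form on $X$, the Laplacian has compact resolvent and $H^\bullet_{(2)}(M)\cong IH^\bullet(X,\mathbb C)$.*

*Proof.* The isomorphism follows by taking global sections. If $u_i$ is weakly null and bounded in $\operatorname{Dom}D$, then property (C) with $v_i={*}\bar u_i$ gives $\|u_i\|\to0$. ∎

## 5 The Hodge theorem for Kähler–Einstein metrics

We now combine the preceding sections.

**Theorem 5.1.** *Let $\omega=\omega_X+dd^c\phi$ be an admissible metric on $M=X\setminus Z$.*

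1. *We have $d_{\min}=d_{\max}$, this operator has closed range, and*
$$
\mathcal H^k(\omega)\cong H^k_{(2)}(M,\omega)\cong IH^k(X,\mathbb C).
$$
2. *We have $\mathcal H^k=\bigoplus_{p+q=k}\mathcal H^{p,q}$ with $\overline{\mathcal H^{p,q}}=\mathcal H^{q,p}$, and $L^{n-k}\colon\mathcal H^k\to\mathcal H^{2n-k}$ is an isomorphism for $k\le n$. The resulting structures on $IH^\bullet(X,\mathbb C)$ do not depend on $\phi$.*
3. *The estimate (1.1) holds for any two admissible metrics.*
4. *If $\phi$ extends to a continuous $\omega_X$-plurisubharmonic function on $X$, then $\Delta$ has compact resolvent.*

*Proof.* The metric $\omega_X$ is Fredholm by Corollary 4.4, so (1) and (3) follow from Theorems 2.7 and 3.7. Since $P$, $L$ and $\Lambda$ preserve $\mathcal H(\omega)$, the pointwise type and Lefschetz decompositions give (2). The independence of $\phi$ is part of Theorem 3.7.

For (4) we use Richberg's theorem [Ric68]: a continuous strictly $\omega_X$-plurisubharmonic function on $X$ is a uniform limit of smooth ones. Applying it to $(1-\delta)\phi$ with $\delta$ small, we find for each $\epsilon>0$ a Kähler form $\omega_X+dd^c\tau$ on $X$ with $\operatorname{osc}(\phi-\tau)\le\epsilon$. Its spectrum is discrete by Corollary 4.4. Hence (3) gives
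$$
\limsup_{j\to\infty}\lambda_j^k(\omega)^{-1}\le16n\epsilon ,
$$
and so $\lambda_j^k(\omega)\to\infty$. ∎

Let $(X,E)$ be a compact Kähler klt pair, and put $Z:=X_{\rm sing}\cup\operatorname{supp}E$. A *singular Kähler–Einstein metric* is a positive current $\omega=\omega_X+dd^c\phi$ with bounded potential, which is a smooth Kähler metric on $M$ and satisfies $\operatorname{Ric}\omega=\sigma\omega+[E]$ for some $\sigma\in\mathbb R$ [EGZ09, BBEGZ19]. We need two known facts.

- Every such metric satisfies $\omega\ge c\,\omega_X$ for some $c>0$ [CCHSTT25].
- Its potential is continuous if $[\omega_X]$ is proportional to the class of an ample line bundle [EGZ09, CGZ13]. This is always the case for $\sigma\ne0$.

**Corollary 5.2.** *Statements (1)–(3) of Theorem 5.1 hold for every singular Kähler–Einstein metric on a compact Kähler klt pair. If its class is proportional to that of an ample line bundle, then the Hodge Laplacian has discrete spectrum in every degree. In that case $D$, with the signature grading, defines an unbounded Kasparov module over $C(X)$.*

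*Proof.* The first fact makes $\omega$ admissible, and the second allows us to apply (4). For $f\in C^\infty(X)$, the differential $df$ is $\omega$-bounded. So $f$ preserves $\operatorname{Dom}D$, and $[D,f]$ is bounded. ∎

**Remark 5.3.** Log canonical singularities which are not klt lead to unbounded potentials, and are not covered. We also do not compare the Hodge structure in Theorem 5.1(2) with the one given by Saito's theory.

**Example 5.4** (Small resolutions). Let $X$ be a projective Calabi–Yau variety with canonical singularities which admits a small resolution $\tilde X$. Then $IH^\bullet(X)=H^\bullet(\tilde X)$. Hence every singular Ricci-flat metric on $X$ has exactly $b_k(\tilde X)$ independent harmonic $k$-forms, whether or not the singularities are isolated.

**Example 5.5** (A uniform spectral gap). Let $X$ be a connected compact Kähler manifold, and fix $p>1$ and $K>0$. Consider the Kähler metrics $\omega=\omega_X+dd^c\phi$ with $\|\omega^n/\omega_X^n\|_{L^p(\omega_X^n)}\le K$. Kołodziej's theorem [Koł98] gives a constant $B=B(X,\omega_X,p,K)$ with $\operatorname{osc}\phi\le B$. By (1.1), all these metrics satisfy
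$$
\lambda_1^k(\omega)\ge\big(\lambda_1^k(\omega_X)^{-1}+16nB\big)^{-1}\qquad(0\le k\le2n).
$$
This is a uniform Poincaré inequality for forms of every degree, with no assumption on the curvature.
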